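# The optimal mixing rate of Hénon–Sibony maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Hénon–Sibony map of $\mathbb C^k$, and let $d$ be the smaller of the degrees of $f$ and $f^{-1}$. We prove that the measure of maximal entropy is mixing of all orders at rate $d^{-n}$, up to a polynomial factor, for all plurisubharmonic and d.s.h. observables. For Hénon maps the best known rate was $d^{-n/2}$, even for two smooth observables. We also show that the new exponent is optimal for every Hénon–Sibony map.

## 1. Results

A polynomial automorphism $f$ of $\mathbb C^k$ is a *Hénon–Sibony map* if the indeterminacy sets $I_+,I_-\subset\mathbb P^k$ of $f$ and $f^{-1}$ are non-empty and disjoint. For $k=2$ these are the complex Hénon maps. The degrees $d_\pm\ge2$ of $f^{\pm1}$ satisfy $d_+^p=d_-^{k-p}$ for an integer $1\le p\le k-1$. Put
$$d=\min(d_+,d_-).$$
Let $K$ be the compact set of points with bounded full orbit. It carries the unique measure of maximal entropy $\mu$. For integers $0=n_0\le\dots\le n_\kappa$ and real observables $\varphi_0,\dots,\varphi_\kappa$, set
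$$\operatorname{Corr}=\int\prod_{j=0}^\kappa\varphi_j\circ f^{n_j}\,d\mu-\prod_{j=0}^\kappa\int\varphi_j\,d\mu,\qquad g=\min_j(n_{j+1}-n_j).$$

Let $\omega$ be the Fubini–Study form, with $\int\omega^k=1$. The mass of a positive closed $(r,r)$-current is $\|T\|=\langle T,\omega^{k-r}\rangle$. The Banach space $\mathrm{DSH}(\mathbb P^k)$ consists of differences of quasi-plurisubharmonic functions. Its norm is $|\int\varphi\,\omega^k|+\inf\|T^\pm\|$, where $dd^c\varphi=T^+-T^-$ with $T^\pm$ positive and closed.

**Previous results.** Suppose first that $k=2p$, so that $d_+=d_-=d$.

- Dinh [Di] proved the rate $d^{-g/2}$ for two $C^2$ observables. Wu [Wu] extended it to two bounded plurisubharmonic (p.s.h.) observables, and also treated unbounded ones.
- Bianchi and Dinh [BD] proved mixing of all orders for $C^\gamma$ observables, at rate $d^{-(\gamma/2)^{\kappa+1}g/2}$.
- Vergamini and Wu [VW, Proposition 3.1 and Theorem 1.2] proved, for all $\kappa$, the rate $d^{-g/2}$ for bounded p.s.h. observables and $(1+g)^{\kappa+1}d^{-g/2}$ for d.s.h. observables.

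General $p$, and generic birational maps, are treated by Vigny [Vi] and De Thélin–Vigny [DV]. The rate in [DV] for $C^2$ observables is $d_+^{-pg/(2k)}$.

**Theorem 1.** *Let $f$ be any Hénon–Sibony map, $\Omega\subset\mathbb C^k$ a bounded open neighbourhood of $K$, $\kappa\ge1$ and $0<\gamma\le2$. There is a constant $C$, independent of the $n_j$ and $\varphi_j$, such that the following hold.*

*(a) For bounded p.s.h. functions on $\Omega$,*
$$|\operatorname{Corr}|\le C(1+g)^4\,d^{-g}\prod_j\|\varphi_j\|_{L^\infty(\Omega)}.$$

*(b) For functions in $\mathrm{DSH}(\mathbb P^k)$,*
$$|\operatorname{Corr}|\le C(1+g)^{\kappa+5}\,d^{-g}\prod_j\|\varphi_j\|_{\mathrm{DSH}}.$$
*The same holds for all integrable p.s.h. functions on $\Omega$, with the norm of $L^1(\Omega)$.*

*(c) For functions in $C^\gamma(\mathbb P^k)$,*
$$|\operatorname{Corr}|\le C(1+g)^6\,d^{-\gamma g/2}\prod_j\|\varphi_j\|_{C^\gamma}.$$

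Thus the mixing theorem of [VW], proved there with rate $\theta^g$ for $\theta>d^{-1/2}$, holds for every $\theta>d^{-1}$. In (c) the exponent is larger than that of [BD] and does not depend on $\kappa$.

**Theorem 2.** *For every Hénon–Sibony map and every $\kappa\ge1$, neither (a) nor (b) holds with a rate that is $o(d^{-g})$. Moreover, there are $\varphi,\psi\in\mathrm{DSH}(\mathbb P^k)$ with*
$$\limsup_{n\to\infty}|\operatorname{Cov}_\mu(\psi,\varphi\circ f^n)|^{1/n}=1/d.$$

We do not claim that the polynomial factors, or the exponent in (c), are optimal.

**Method.** Put $\lambda=d_+^p$. We introduce a norm on forms of every bidegree. In this norm $\lambda^{-1}f^*$ contracts by $d^{-1/2}$ in bidegrees $(p\pm1,p)$ and $(p,p\pm1)$. It contracts by $d^{-1}$ in the four *corner bidegrees* $(p\pm1,p\pm1)$. Using homotopies for $\partial$ and then for $\bar\partial$, we express $(f^n)^*$ on $(p,p)$-forms through its action on cohomology and on the corner bidegrees.

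The norm extends the Dinh–Sibony norms defined by domination by closed currents, including their complex Sobolev norm [DS1]. Averaging over discs of automorphisms of $\mathbb P^k$ comes from [DS2]. For Anosov maps, the action on forms and cohomology is used to study mixing rates in [BKL, Ga]. The truncation deducing (b) from (a) is that of [Wu, VW]. For splitting a correlation at its largest gap, compare [Ve].

## 2. Standard facts

Constants may depend on $f,\Omega,\kappa,\gamma$. For (F1)–(F3) see [Si, DS3].

**(F1)** The map $f$ is holomorphic on $\mathbb P^k\setminus I_+$ and sends the points at infinity of this set into $I_-$. The set $I_+$ has arbitrarily small open neighbourhoods mapped into themselves by $f^{-1}$. Taking complements, every compact subset of $\mathbb P^k\setminus I_+$ lies in a compact set $L\subset\mathbb P^k\setminus I_+$ with $f(L)\subset L$. The symmetric statements hold for $f^{-1}$. By the chain rule, the derivatives of order at most $3$ of $f^{\pm m}:\mathbb C^k\to\mathbb P^k$ grow at most exponentially in $m$ on bounded sets.

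**(F2)** The number $\lambda_r=\int_{\mathbb C^k}f^*\omega^r\wedge\omega^{k-r}$ equals $d_+^r$ for $r\le p$ and $d_-^{k-r}$ for $r\ge p$. Hence $\lambda_p=\lambda$, and $\lambda_r\le\lambda/d$ for $r\ne p$.

**(F3)** The functions $G_N^\pm=\frac12d_\pm^{-N}\log(1+|f^{\pm N}|^2)$ converge to locally Hölder p.s.h. functions $G^\pm\ge0$, with error $O(d_\pm^{-N})$ on bounded sets. We have $dd^cG_0^\pm=\omega$ and
$$\mu=(dd^cG^+)^p\wedge(dd^cG^-)^{k-p}.$$
The function $G=\max(G^+,G^-)$ vanishes exactly on $K$, and $G-\log^+|z|$ is bounded.

**(F4)** By [DNS], $\mu$ is locally moderate. Thus there are $C,c>0$ such that $\mu\{|\varphi|>t\}\le Ce^{-ct}$ for all $t\ge0$ and all p.s.h. $\varphi$ on $\Omega$ with $\|\varphi\|_{L^1(\Omega)}\le1$.

We write $F=f^*$. On measurable forms, this means the pointwise pull-back on $\mathbb C^k$.

## 3. A norm on forms of any bidegree

Let $\alpha=\sum\alpha_{IJ}dz_I\wedge d\bar z_J$ have bidegree $(r,s)$. For $v\in\bigwedge^rT^{1,0}$ and $w\in\bigwedge^sT^{1,0}$, put $\alpha(v,w)=\sum\alpha_{IJ}v_I\bar w_J$. For an $(r,r)$-form $R$, put $R[v]=i^{-r^2}R(v,v)$.

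We use *Hermitian positivity*: $R\ge0$ means that $R[v]\ge0$ for all $v$, decomposable or not. Equivalently, $R$ is pointwise a sum of terms $i^{r^2}\xi\wedge\bar\xi$, with $\xi$ of type $(r,0)$. This notion is self-dual, and so extends to currents. It is preserved by wedge products, holomorphic pull-backs and direct images.

For $R,S\ge0$ of bidegrees $(r,r)$ and $(s,s)$, write $\alpha\prec(R,S)$ if, almost everywhere,
$$|\alpha(v,w)|^2\le R[v]\,S[w]\quad\text{for all }v,w.$$
By the singular value decomposition, this holds at a point exactly when one can write
$$\alpha=\sum_l\xi_l\wedge\bar\eta_l,\qquad\sum_l i^{r^2}\xi_l\wedge\bar\xi_l\le R,\qquad\sum_l i^{s^2}\eta_l\wedge\bar\eta_l\le S.$$
Consequently, if $\alpha\prec(R,S)$ and $\alpha'\prec(R',S')$, then
$$\alpha\wedge\alpha'\prec(R\wedge R',S\wedge S'),\qquad\alpha+\alpha'\prec(R+R',S+S'),\tag{1}$$
the latter when the bidegrees agree.

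For measurable forms on $\mathbb P^k$, with $R\ge0$, define the possibly infinite quantities
$$m(R)=\inf\{\|T\|:\ T\text{ a positive closed current},\ T\ge R\},$$
$$\|\alpha\|_*=\inf\{\sqrt{m(R)m(S)}:\ \alpha\prec(R,S)\}.$$
The function $m$ is monotone, homogeneous and subadditive. Replacing $(R,S)$ by $(cR,S/c)$ balances $m(R)$ and $m(S)$. So (1) gives the triangle inequality for $\|\cdot\|_*$. Complex conjugation preserves this norm, and on functions it is the $L^\infty$ norm.

Two observations reduce estimates on $m$ to smooth closed forms.

*Regularization.* Suppose $0\le R\le T$ with $T$ closed. Averaging over $U(k+1)$ against a smooth approximate identity gives smooth forms $0\le R_j\le T_j$. Here $T_j$ is closed and $\|T_j\|=\|T\|$. Also $R_j\to R$ in $L^1$, and almost everywhere along a subsequence.

*Fatou property.* If $0\le R_j\to R$ almost everywhere, then $m(R)\le\liminf m(R_j)$. Indeed, take a weak limit of nearly optimal dominating currents. By Fatou's lemma, applied against positive test forms, it dominates $R$.

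**Lemma 3.** *For $\alpha$ of bidegree $(r,s)$ and $\beta$ of any bidegree:*

1. $\|\alpha\|_{L^1}\lesssim\|\alpha\|_*\lesssim\|\alpha\|_\infty$;
2. $\|\alpha\wedge\beta\|_*\le\|\alpha\|_*\|\beta\|_*$;
3. $\|F\alpha\|_*\le\sqrt{\lambda_r\lambda_s}\,\|\alpha\|_*$.

*In particular, $F$ has norm at most $\lambda$ in every bidegree, and at most $\lambda/d$ in the corner bidegrees. The operator $(f^{-1})^*$ also has norm at most $\lambda$.*

*Proof.* If $\alpha\prec(R,S)$, then $|\alpha|^2\lesssim|R||S|$. Also $\|R\|_{L^1}\lesssim m(R)$. Cauchy–Schwarz gives the first inequality in item 1. The second follows by taking multiples of $\omega^r$ and $\omega^s$ for $R$ and $S$.

For smooth positive closed forms $T,T'$, cohomology gives $\|T\wedge T'\|=\|T\|\|T'\|$. If $T$ has bidegree $(r,r)$, computing on a resolution of $f$ shows that $FT$ is an integrable positive closed form of mass $\lambda_r\|T\|$. Regularization and the Fatou property now give, for all $R,R'\ge0$,
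$$m(R\wedge R')\le m(R)m(R'),\qquad m(FR)\le\lambda_r\,m(R).$$
Item 2 follows from (1). Item 3 follows because $\alpha\prec(R,S)$ implies $F\alpha\prec(FR,FS)$. The last assertions follow from (F2), applied to $f$ and $f^{-1}$. ∎

## 4. Homotopy operators

### Construction

Fix a smooth probability measure $\nu$ on the space of complex $(k+1)\times(k+1)$ matrices $\mathbf a$. We take it compactly supported in $\{\|\mathbf a\|<1/2\}$ and invariant under $\mathbf a\mapsto e^{i\theta}\mathbf a$.

For $t\in\mathbb C$ with $|t|\le1$, let $\tau_{t\mathbf a}$ be the automorphism of $\mathbb P^k$ with matrix $\mathrm{Id}+t\mathbf a$. Let $X_{t,\mathbf a}$ be the holomorphic vector field with $\partial_t\tau_{t\mathbf a}=X_{t,\mathbf a}\circ\tau_{t\mathbf a}$. With $\iota$ denoting contraction, put
$$M_t\alpha=\int\tau_{t\mathbf a}^*\alpha\,d\nu(\mathbf a),\qquad J_t\alpha=\int\tau_{t\mathbf a}^*(\iota_{X_{t,\mathbf a}}\alpha)\,d\nu(\mathbf a).$$
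Then $M_0=1$, and $M_t=M_1$ for $|t|=1$.

The operators $J_t$ are uniformly bounded on $L^1$. For $t\ne0$, the map $\mathbf a\mapsto\tau_{t\mathbf a}(x)$ is a submersion for every $x$. Hence $M_t$ and $J_t$ have smooth kernels, with uniform bounds for $t_0\le|t|\le1$ when $t_0>0$ is fixed.

The family is holomorphic in $t$, so Cartan's formula reads
$$\partial_tM_t=\partial J_t+J_t\partial,\qquad\bar\partial J_t+J_t\bar\partial=0.$$
Let $d^2t$ be area measure. The Cauchy–Pompeiu formula gives
$$1-M_1=-\frac1\pi\int_{|t|<1}\partial_tM_t\,\frac{d^2t}{\bar t}.$$

Let $H$ be the harmonic projection and $\mathcal G$ the Green operator of the $\partial$-Laplacian of $\mathbb P^k$. For $0\le\varepsilon\le1/2$, define
$$h_\varepsilon=-\frac1\pi\int_{\varepsilon<|t|<1}J_t\,\frac{d^2t}{\bar t}+\partial^*\mathcal GM_1,\qquad h=h_0,\qquad\Pi=HM_1.$$
Let $\bar h_\varepsilon$ and $\bar h$ be the complex conjugate operators. Thus $h$ has bidegree $(-1,0)$ and $\bar h$ has bidegree $(0,-1)$.

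Hodge theory gives $\partial\partial^*\mathcal G+\partial^*\mathcal G\partial=1-H$. By the Kähler identities, $\partial^*\mathcal G$ anticommutes with $\bar\partial$. Since $M_1$ commutes with $\partial$ and $\bar\partial$, we obtain
$$\partial h+h\partial=1-\Pi=\bar\partial\bar h+\bar h\bar\partial,\qquad\bar\partial h=-h\bar\partial.\tag{2}$$
These identities extend from smooth forms to currents by continuity.

The operator $\Pi$ vanishes in bidegree $(r,s)$ if $r\ne s$. Its products with $\partial$ and $\bar\partial$, in either order, vanish. In bidegree $(p,p)$,
$$\Pi\alpha=\Lambda(\alpha)\,\omega^p,\qquad\Lambda(\alpha)=\int M_1\alpha\wedge\omega^{k-p}.$$
The functional $\Lambda$ is the pairing with a fixed smooth closed form cohomologous to $\omega^{k-p}$. In particular $\Lambda(F\omega^p)=\lambda$.

### Estimates

**Lemma 4.** *For $0<\varepsilon\le1/2$, we have $\|h_\varepsilon\alpha\|_*\lesssim\sqrt{\log(1/\varepsilon)}\,\|\alpha\|_*$. The same holds for $\bar h_\varepsilon$.*

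*Proof.* The operator $\partial^*\mathcal GM_1$ is bounded from $L^1$ to $L^\infty$, hence bounded for $\|\cdot\|_*$. It remains to treat the integral term.

Let $\alpha\prec(R,S)$ have bidegree $(r,s)$, with $r\ge1$. Abbreviate $\tau=\tau_{t\mathbf a}$ and $X=X_{t,\mathbf a}$. Then
$$|(\tau^*\iota_X\alpha)(v,w)|^2\le R[X\wedge\tau_*v]\;S[\tau_*w].$$
Apply Cauchy–Schwarz in $(t,\mathbf a)$, putting the singular weight on the second factor. This gives
$$\int_{\varepsilon<|t|<1}J_t\alpha\,\frac{d^2t}{\bar t}\prec(R^\flat,S^\sharp),$$
where
$$R^\flat[v]=\iint_{|t|<1}R[X\wedge\tau_*v]\,d^2t\,d\nu,\qquad S^\sharp=\iint_{\varepsilon<|t|<1}\tau^*S\,\frac{d^2t}{|t|^2}\,d\nu.$$
Automorphisms of $\mathbb P^k$ preserve the mass of positive closed currents. Hence $m(S^\sharp)\le2\pi\log(1/\varepsilon)\,m(S)$.

We claim that $m(R^\flat)\lesssim m(R)$. The map $R\mapsto R^\flat$ is monotone and continuous on $L^1$. By regularization and the Fatou property, we may assume that $R$ is smooth and closed.

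Consider the rational map
$$\Theta:\mathbb P^1\times\mathbb P^{(k+1)^2}\times\mathbb P^k\dashrightarrow\mathbb P^k,\qquad\Theta(t,\mathbf a,x)=\tau_{t\mathbf a}(x),$$
and the projection $\operatorname{pr}$ to the last factor. Regard $\nu$ as a smooth positive form of top degree on the middle factor; it is closed. Working on a fixed resolution of $\Theta$, put
$$T=\operatorname{pr}_*(\nu\wedge\Theta^*R).$$
This is a positive closed $(r-1,r-1)$-current. Its mass depends only on the cohomology class of $R$, and does so linearly. So it is a constant times $\|R\|$. The contribution of $\{|t|<1\}$ to $T$ is a fixed positive multiple of $R^\flat$, and the remaining contribution is positive. This proves the claim and the lemma. ∎

Next we specify a space on which $F$, $h$ and $\bar h$ can be composed. Let $\mathcal E$ be the space of integrable forms on $\mathbb P^k$ that are smooth outside $I_+$. For compact $L\subset\mathbb P^k\setminus I_+$, put
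$$|\alpha|_L=\|\alpha\|_{L^1}+\sup_L|\alpha|.$$
Let $\mathfrak D=\{1,\partial,\bar\partial,\partial\bar\partial\}$. Let $\mathcal D$ be the space of $\alpha$ such that the current $D\alpha$ belongs to $\mathcal E$ for every $D\in\mathfrak D$.

**Lemma 5.** *The operators $F,h_\varepsilon,\bar h_\varepsilon$ preserve $\mathcal E$. The operators $F,h,\bar h$ preserve $\mathcal D$, and $F$ commutes with $\partial$ and $\bar\partial$ on $\mathcal D$. Moreover:*

1. *Every compact subset of $\mathbb P^k\setminus I_+$ lies in a compact $L\subset\mathbb P^k\setminus I_+$ for which $|F\alpha|_L\le C_L|\alpha|_L$.*
2. *For every such $L$ there is a compact $L'\subset\mathbb P^k\setminus I_+$ such that, for $0\le\varepsilon\le1/2$,*
$$|h_\varepsilon\alpha|_L\le C_L|\alpha|_{L'},\qquad|(h-h_\varepsilon)\alpha|_L\le C_L\,\varepsilon\,|\alpha|_{L'}.$$
*The same holds for $\bar h$.*

*Proof.* Fix a smooth function $\zeta$ equal to $1$ near $I_-$ and to $0$ near $I_+$. Let $\alpha\in\mathcal E$.

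The form $\zeta\alpha$ is smooth. So $F(\zeta\alpha)$ is obtained by pulling back to a resolution of $f$ and pushing down, and its $L^1$ norm is $O(\|\zeta\alpha\|_\infty)$.

The form $(1-\zeta)\alpha$ has compact support in the set where $f^{-1}$ is holomorphic. So $F((1-\zeta)\alpha)$ is its direct image under $f^{-1}$, and its $L^1$ norm is $O(\|\alpha\|_{L^1})$.

Both operations commute with $\partial$ and $\bar\partial$. By (F1), $F\alpha$ is smooth outside $I_+$. This proves the assertions about $F$. For item 1, take $L\supset\operatorname{supp}\zeta$ with $f(L)\subset L$.

Given $L$, choose $t_0>0$ so small that the sets $\tau_{t\mathbf a}(L)$ with $|t|\le t_0$ lie in one compact set $L'$ avoiding $I_+$. Then $|J_t\alpha|_L\le C_L|\alpha|_{L'}$ for $|t|\le t_0$. The same bound holds for $t_0\le|t|\le1$, because $J_t$ is then uniformly smoothing. Since $\int_{|t|<\varepsilon}|t|^{-1}d^2t=2\pi\varepsilon$, item 2 follows. The same splitting shows that $h_\varepsilon\alpha$ is smooth outside $I_+$. Finally, (2) and its conjugate show that $h$ and $\bar h$ preserve $\mathcal D$. ∎

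For $\ell\ge1$ and a smooth form $\alpha$ on $\mathbb P^k$, put
$$\|\alpha\|_\ell=\|\alpha\|_*+e^{-\ell}\|\alpha\|_\infty,\qquad\mathcal N_\ell(\alpha)=\sum_{D\in\mathfrak D}\|D\alpha\|_\ell.$$
Consider a composition of $n$ letters $F$ and $q\le4$ letters $h$ or $\bar h$, applied to forms of a given bidegree. Call it a *good word* if all but at most two of the letters $F$ act in a corner bidegree.

**Lemma 6.** *Let $W$ be a good word with $n\le\ell$. For smooth forms $\alpha,\beta$ of the appropriate bidegrees,*
$$\Big|\int W\alpha\wedge\beta\Big|\lesssim\ell^{q/2}(\lambda/d)^n\,\|\alpha\|_\ell\|\beta\|_\ell.$$

*Proof.* Let $W_\varepsilon$ be obtained from $W$ by replacing $h,\bar h$ with $h_\varepsilon,\bar h_\varepsilon$. Lemmas 3 and 4 give
$$\Big|\int W_\varepsilon\alpha\wedge\beta\Big|\lesssim(\log(1/\varepsilon))^{q/2}(\lambda/d)^n\|\alpha\|_*\|\beta\|_*.$$
The word consists of at most five powers of $F$ separated by homotopies. Fix $L_0,\dots,L_4$ as in Lemma 5(1), with $L_{j+1}\supset L_j'$. Replacing the homotopies one at a time gives
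$$\|(W-W_\varepsilon)\alpha\|_{L^1}\le C_0^{\,n+1}\,\varepsilon\,\|\alpha\|_\infty,$$
where $C_0\ge1$ is independent of $W$ and $\varepsilon$. Take $\varepsilon=(eC_0)^{-2\ell}$. The contribution of $W-W_\varepsilon$ to the integral is then $O(e^{-2\ell}\|\alpha\|_\infty\|\beta\|_\infty)$. Since $\lambda/d\ge1$, the lemma follows. ∎

## 5. The iterates have approximately rank one

**Proposition 7.** *For each $n\ge1$ there are linear functionals $u,v$ with the following property. For all $\ell\ge n$ and all smooth forms $A,B$ on $\mathbb P^k$, of bidegrees $(p,p)$ and $(k-p,k-p)$,*
$$\Big|\lambda^{-n}\int F^nA\wedge B-v(A)\,u(B)\Big|\lesssim\ell^4d^{-n}\,\mathcal N_\ell(A)\,\mathcal N_\ell(B).$$

*Proof.* All operator identities below are on $\mathcal D$.

*Step 1: splitting with $\partial$.* In bidegree $(p,p)$ write $1=P+\Pi+Q$, with $P=\partial h$ and $Q=h\partial$. By (2), $\partial h\partial=\partial$. Since $F$ commutes with $\partial$,
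$$PFP=FP,\qquad QFQ=QF,\qquad\Pi F\Pi=\lambda\Pi,\qquad\Pi FP=QFP=QF\Pi=0.$$
Insert $1=P+\Pi+Q$ in the $n+1$ positions before, between and after the factors of $F^n$. Read from left to right, a surviving term has some letters $P$, then some letters $\Pi$, then some letters $Q$.

The terms without $\Pi$ have sum
$$Y_n=\partial F^nh+hF^n\partial+\sum_{a+c=n-1}\partial F^a(hFh)F^c\partial,\tag{3}$$
where $a,c\ge0$. To write the other terms, put $U_0=V_0=1$ and, for $a,c\ge1$,
$$U_a=\partial F^{a-1}hF,\qquad V_c=FhF^{c-1}\partial.$$
Then
$$F^n=Y_n+\sum_{a+c\le n}\lambda^{n-a-c}\,U_a\Pi V_c.\tag{4}$$

*Step 2: splitting $Y_n$ with $\bar\partial$.* In bidegrees $(p\pm1,p)$ we have $\Pi=0$, so $1=\bar\partial\bar h+\bar h\bar\partial$. Suppose that $X_1,\dots,X_n$ commute with $\bar\partial$, and that the composition $X_1\cdots X_n$ passes only through these two bidegrees. The expansion of Step 1 now gives
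$$\begin{aligned}X_1\cdots X_n={}&\bar\partial X_1\cdots X_n\bar h+\bar hX_1\cdots X_n\bar\partial\\&+\sum_{j=1}^n\bar\partial X_1\cdots X_{j-1}(\bar hX_j\bar h)X_{j+1}\cdots X_n\bar\partial.\end{aligned}\tag{5}$$
On the right, each $X_i$ acts on forms of second degree $p\pm1$, except the one in parentheses.

By (2), the operator $hFh$ commutes with $\bar\partial$. In (3) it maps bidegree $(p+1,p)$ to $(p-1,p)$. All other letters $F$ in (3) act in one of these two bidegrees. We can therefore apply (5) to both occurrences of $F^n$ in (3), and to each $F^a(hFh)F^c$, treating $hFh$ as a single factor. Where needed, we use $\bar\partial h=-h\bar\partial$ to move $\bar\partial$ past an outermost $h$.

This writes $Y_n$ as a sum of $(n+2)^2$ terms $\pm DWD'$ with $D,D'\in\mathfrak D$. Each $W$ has $n$ letters $F$ and at most four homotopies. A letter $F$ acts outside the corner bidegrees only if it lies inside $hFh$ or inside $\bar hX_j\bar h$. So $W$ is good. Integration by parts and Lemma 6 give
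$$\lambda^{-n}\Big|\int Y_nA\wedge B\Big|\lesssim n^2\ell^2d^{-n}\,\mathcal N_\ell(A)\,\mathcal N_\ell(B).\tag{6}$$

*Step 3: the terms containing $\Pi$.* Put
$$u_a(B)=\lambda^{-a}\int U_a\omega^p\wedge B,\qquad v_c(A)=\lambda^{-c}\Lambda(V_cA).$$
The $(p-1,p)$-form $hF\omega^p$ is $\bar\partial$-closed, so it equals $\bar\partial\bar hhF\omega^p$. Hence, for $a\ge1$,
$$U_a\omega^p=\partial\bar\partial\,(F^{a-1}\bar hhF)\,\omega^p.$$
Next, $\Lambda Fh\bar\partial=-\Lambda\bar\partial Fh=0$. Applying $1=\bar\partial\bar h+\bar h\bar\partial$ to the $(p+1,p)$-form $F^{c-1}\partial A$ therefore gives, for $c\ge1$,
$$\Lambda(V_cA)=\Lambda\big((Fh\bar hF^{c-1})\,\bar\partial\partial A\big).$$
Both words in parentheses are good, with $q=2$. By Lemma 6, for $1\le a,c\le n$,
$$|u_a(B)|\lesssim\ell\,d^{-a}\mathcal N_\ell(B),\qquad|v_c(A)|\lesssim\ell\,d^{-c}\mathcal N_\ell(A).\tag{7}$$

Set $u=\sum_{a=0}^nu_a$ and $v=\sum_{c=0}^nv_c$. By (4),
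$$\lambda^{-n}\int F^nA\wedge B-v(A)u(B)=\lambda^{-n}\int Y_nA\wedge B-\sum_{\substack{1\le a,c\le n\\a+c>n}}v_c(A)u_a(B).$$
Now (6) and (7) finish the proof. ∎

## 6. The covariance of two blocks

Fix a ball $\mathbb B\subset\mathbb C^k$ containing the closed $1$-neighbourhood of $\Omega$. Let $\sigma\ge1$, and let $\ell\ge1$ be an integer. Call a real function $\varphi\in C_c^\infty(\mathbb B)$ *$(\sigma,\ell)$-admissible* if
$$|\varphi|\le1,\qquad\|\partial\varphi\|_*^2\le\sigma,\qquad\|\partial\bar\partial\varphi\|_*\le\sigma,\qquad\|\varphi\|_{C^2}\le e^\ell.$$
A *forward $(\sigma,\ell)$-block* is a product $\prod_{j=0}^q\varphi_j\circ f^{m_j}$ of such functions, with $q\le\kappa$ and $0=m_0\le\dots\le m_q\le\ell$. A *backward block* is defined in the same way with $f^{-1}$.

**Proposition 8.** *Let $\Phi$ be a forward $(\sigma,\ell)$-block and $\Psi$ a backward $(\sigma',\ell)$-block. For $1\le n\le\ell$,*
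$$|\operatorname{Cov}_\mu(\Psi,\Phi\circ f^n)|\lesssim\min(1,\ \sigma\sigma'\ell^4d^{-n}).$$

*Proof.* Fix $\chi_0\in C_c^\infty(\mathbb B)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $K$. Put $\Phi_0=\Psi_0=\chi_0$, $\Phi_1=\Phi$ and $\Psi_1=\Psi$. The covariance is the determinant of the matrix
$$Z_{ij}=\int(\Phi_i\circ f^n)\,\Psi_j\,d\mu,\qquad i,j\in\{0,1\}.$$
For an integer $N\ge\ell$, define smooth forms supported in $\mathbb B$ by
$$A_i=\Phi_i\,\lambda^{-N}(f^N)^*\omega^p,\qquad B_j=\Psi_j\,\lambda^{-N}(f^{-N})^*\omega^{k-p}.$$
Then
$$\lambda^{-n}\int F^nA_i\wedge B_j=\int(\Phi_i\circ f^n)\Psi_j\,(dd^cG^+_{N+n})^p\wedge(dd^cG_N^-)^{k-p}.$$

Replace the potentials by $G^\pm$ one at a time and integrate by parts. By (F3) and the Chern–Levine–Nirenberg inequality, the last integral differs from $Z_{ij}$ by $O(d^{-N}\|(\Phi_i\circ f^n)\Psi_j\|_{C^2})$. By (F1), this $C^2$ norm is at most $e^{C\ell}$. So we can take $N=C_1\ell$, with $C_1$ a fixed large integer, to get
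$$\lambda^{-n}\int F^nA_i\wedge B_j=Z_{ij}+O(d^{-\ell}).\tag{8}$$
Again by (F1), the $C^2$ norms of $A_i$ and $B_j$ are at most $e^{\ell'}$, where $\ell'=C_2\ell\ge\ell$.

For $D\in\mathfrak D$, the Leibniz rule writes $DA_1$ as a sum of at most $(\kappa+1)^2$ terms
$$\pm\lambda^{-N}\,D_0\varphi_0\wedge F^{m_1}\Big(D_1\varphi_1\wedge F^{m_2-m_1}\big(\cdots(D_q\varphi_q\wedge F^{N-m_q}\omega^p)\big)\Big).$$
Here the $D_j\in\mathfrak D$ contain in total at most one $\partial$ and one $\bar\partial$, so $\prod_j\|D_j\varphi_j\|_*\le\sigma$. There are $N$ letters $F$, each of norm at most $\lambda$. Lemma 3 gives $\|DA_1\|_*\lesssim\sigma$. The same argument applies to $A_0$ and, with $f^{-1}$, to $B_0$ and $B_1$. Thus
$$\mathcal N_{\ell'}(A_i)\lesssim\sigma,\qquad\mathcal N_{\ell'}(B_j)\lesssim\sigma'.$$

By (8) and Proposition 7,
$$|Z_{ij}-v(A_i)u(B_j)|\le E:=C\sigma\sigma'\ell^4d^{-n}.$$
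The matrix $(v(A_i)u(B_j))$ has determinant zero, and $|Z_{ij}|\le1$. Hence $|\det Z|\le\min(2,\,4E+2E^2)\le6\min(1,E)$. ∎

## 7. Proof of Theorem 1

We first need a quantitative regularization of bounded p.s.h. functions. Let $\rho_\eta$ be a standard radial mollifier of radius $\eta$ on $\mathbb C^k$.

**Lemma 9.** *There are $b,\eta_0\in(0,1)$ with the following property. For every p.s.h. function $\varphi$ on $\Omega$ with $|\varphi|\le1$, and every $0<\eta\le\eta_0$, there is a real $\varphi_\eta\in C_c^\infty(\Omega)$ with $|\varphi_\eta|\le1$ and*
$$\|\partial\varphi_\eta\|_*+\|\partial\bar\partial\varphi_\eta\|_*\lesssim1,\qquad\|\varphi_\eta\|_{C^2}\lesssim\eta^{-2},\qquad\|\varphi_\eta-\varphi\|_{L^1(\mu)}\lesssim\eta^b.$$

*Proof.* By (F3), choose $c>0$ such that the compact set $\{G\le3c\}$ lies in $\Omega$. Fix a smooth cutoff $0\le\chi\le1$, supported in $\{G<c\}$ and equal to $1$ on $K$. For small $\eta$, the function $u_\eta=\varphi*\rho_\eta$ is smooth and p.s.h. near $\{G\le3c\}$. Put $\varphi_\eta=\chi u_\eta$. The sup and $C^2$ bounds are clear.

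Let $w$ be smooth and p.s.h. on $\{G<3c\}$, with $|w|\le1$. The function $\max(w,2G/c-3)$ equals $w$ on $\{G<c\}$, and equals $2G/c-3$ where $G>2c$. It therefore extends to a p.s.h. function on $\mathbb C^k$ that is at most $(2/c)\log^+|z|+O(1)$. It follows that
$$m(\mathbf 1_{\{G<c\}}\,dd^cw)\le2/c.$$
Apply this to $w=u_\eta$ and to $w=e^{u_\eta-1}$. We obtain uniform bounds for $m$ of the restrictions of $i\partial\bar\partial u_\eta$ and $i\partial u_\eta\wedge\bar\partial u_\eta$ to $\{G<c\}$. Now $\partial u_\eta\prec(i\partial u_\eta\wedge\bar\partial u_\eta,1)$, and $R\prec(R,R)$ for every $R\ge0$. The Leibniz rule and Lemma 3 give the $*$-norm bounds.

For the last estimate, let $0<\eta'<\eta$ and $y=\chi(u_\eta-u_{\eta'})\ge0$. Let $\mu_j$ be the wedge product of $\omega^{k-j}$ with the first $j$ of the $k$ factors $dd^cG^\pm$ of $\mu$. Put $E_j=\int y\,d\mu_j$. Moving the convolutions onto the smooth density of $\chi\omega^k$ gives $E_0\lesssim\eta$.

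Write $\mu_j=dd^cG^\pm\wedge T$ and $\mu_{j-1}=\omega\wedge T$. The Chern–Levine–Nirenberg and Cauchy–Schwarz inequalities bound the mass of $dd^cy\wedge T$ uniformly. Let $\beta>0$ be a Hölder exponent of $G^\pm$ on $\mathbb B$. For $0<\delta\le1$,
$$E_j=\int y\,dd^c(G^\pm*\rho_\delta)\wedge T+\int(G^\pm-G^\pm*\rho_\delta)\,dd^cy\wedge T\lesssim\delta^{-2}E_{j-1}+\delta^\beta.$$
If $E_{j-1}\lesssim\eta^{b'}$, the choice $\delta=\eta^{b'/3}$ bounds $E_j$ by a positive power of $\eta$. After $k$ steps we get $E_k\lesssim\eta^b$. Finally let $\eta'\to0$, so that $u_{\eta'}$ decreases to $\varphi$. ∎

### Reduction to the largest gap

In (a) and (c), normalize all observables to have norm at most $1$. Choose $i$ such that $n=n_{i+1}-n_i$ is the *largest* gap. The case $n=0$ is trivial, so assume $n\ge1$. Then $g\le n$ and $n_\kappa\le\kappa n$. Put
$$\Psi=\prod_{j\le i}\varphi_j\circ f^{n_j-n_i},\qquad\Phi=\prod_{j>i}\varphi_j\circ f^{n_j-n_{i+1}}.$$
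By invariance of $\mu$,
$$\operatorname{Corr}=\operatorname{Cov}_\mu(\Psi,\Phi\circ f^n)+\Big(\int\Psi\,d\mu\int\Phi\,d\mu-\prod_j\int\varphi_j\,d\mu\Big).$$
For fixed $a\ge0$ and $0<\theta<1$, we have $(1+x)^a\theta^x\lesssim(1+g)^a\theta^g$ whenever $x\ge g$. The term in parentheses is therefore handled by induction on $\kappa$, starting from the trivial case of a single observable. It suffices to bound the covariance by $Cn^4d^{-n}$ in (a), and by $Cn^6d^{-\gamma n/2}$ in (c).

### Proof of (a)

Apply Lemma 9 to each $\varphi_j$, with $\eta=\eta_0d^{-n/b}$. By invariance of $\mu$ and the sup bounds, replacing the $\varphi_j$ with their regularizations changes the covariance by $O(d^{-n})$. After this replacement, $\Phi$ and $\Psi$ are forward and backward $(\sigma,\ell)$-blocks, with $\sigma=O(1)$ and $\kappa n\le\ell=O(n)$. Proposition 8 gives the bound $O(n^4d^{-n})$. ∎

### Proof of (b)

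On $\Omega$, a function of DSH norm at most $1$ is a difference of two p.s.h. functions with uniformly bounded $L^1(\Omega)$ norms [VW, Lemma 2.1]. So we may assume that each $\varphi_j$ is p.s.h., with $\|\varphi_j\|_{L^1(\Omega)}\le1$.

Fix an open set $\Omega'$ with $K\subset\Omega'\Subset\Omega$. The $\varphi_j$ are uniformly bounded above on $\Omega'$. For large $t$, the p.s.h. functions $\varphi_j'=\max(\varphi_j,-t)$ thus satisfy $|\varphi_j'|\le t$ on $\Omega'$. By (F4), all $\varphi_j$ and $\varphi_j'$ are uniformly bounded in $L^{\kappa+1}(\mu)$, and
$$\|\varphi_j-\varphi_j'\|_{L^{\kappa+1}(\mu)}\lesssim e^{-ct/(\kappa+1)}.$$
Hölder's inequality and part (a) on $\Omega'$ give
$$|\operatorname{Corr}|\lesssim t^{\kappa+1}(1+g)^4d^{-g}+e^{-ct/(\kappa+1)}.$$
Take $t=C(1+g)$ with $C$ large. ∎

### Proof of (c)

After multiplying by a fixed cutoff equal to $1$ on $K$, we may assume that the $\varphi_j$ are supported in $\Omega$. Put $\varphi_j^{(s)}=\varphi_j*\rho_{2^{-s}}$ for integers $s\ge0$, and $\varphi_j^{(-1)}=0$. The mollifier is even and $\gamma\le2$, so for $r=0,1,2$ we have the standard estimates
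$$\|\varphi_j-\varphi_j^{(s)}\|_\infty\lesssim2^{-\gamma s},\qquad\|\varphi_j^{(s)}\|_{C^r}\lesssim2^{rs},\qquad\|\varphi_j^{(s)}-\varphi_j^{(s-1)}\|_{C^r}\lesssim2^{(r-\gamma)s}.$$

Define $\Phi^{(s)}$ and $\Psi^{(s)}$ using the $\varphi_j^{(s)}$, and let $s_0=\lceil n\log_4d\rceil$. Replacing $\Phi,\Psi$ by $\Phi^{(s_0)},\Psi^{(s_0)}$ changes the covariance by $O(d^{-\gamma n/2})$.

For $0\le s\le s_0$, expand $\Phi^{(s)}-\Phi^{(s-1)}$ by changing one factor at a time. By the estimates above and Lemma 3(1), it is a sum of at most $\kappa$ forward $(4^s,\ell)$-blocks with coefficients $O(2^{-\gamma s})$. One value of $\ell$, with $\kappa n\le\ell=O(n)$, works for all these $s$. The same holds for $\Psi$ with backward blocks.

Proposition 8 and the inequality $\min(1,x)\le x^{\gamma/2}$ now give
$$|\operatorname{Cov}_\mu(\Psi^{(s_0)},\Phi^{(s_0)}\circ f^n)|\lesssim\sum_{s,s'=0}^{s_0}2^{-\gamma(s+s')}\big(4^{s+s'}\ell^4d^{-n}\big)^{\gamma/2}\lesssim n^6d^{-\gamma n/2}.$$
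This proves (c). ∎

## 8. Proof of Theorem 2

The map $f^{-1}$ has the same measure $\mu$, and $\operatorname{Cov}_\mu(\psi,\varphi\circ f^{-n})=\operatorname{Cov}_\mu(\varphi,\psi\circ f^n)$. So we may assume $d=d_+$.

The measure $\mu$ is not a Dirac mass. Choose a real $\varphi\in C_c^\infty(\mathbb C^k)$ with $\operatorname{Var}_\mu(\varphi)>0$, scaled so that $dd^c\varphi\ge-\omega$. Put
$$\psi_n=d^{-n}\,\varphi\circ f^n.$$
The current $T_n=d^{-n}(f^n)^*\omega$ is positive and closed of mass $1$, and $T_n+dd^c\psi_n\ge0$. Hence the $\psi_n$ are bounded in $\mathrm{DSH}(\mathbb P^k)$. Also, $\psi_n=(\psi_n+G_n^+)-G_n^+$ is a difference of p.s.h. functions that are bounded on $\Omega$ uniformly in $n$. This includes $\varphi=\psi_0$. On the other hand,
$$\operatorname{Cov}_\mu(\psi_n,\varphi\circ f^n)=d^{-n}\operatorname{Var}_\mu(\varphi).$$
This excludes any rate $o(d^{-g})$ in (a) and (b) when $\kappa=1$. For larger $\kappa$, take $n_j=jn$ and let the remaining observables equal $1$.

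Finally, the functionals $\psi\mapsto n\,d^n\operatorname{Cov}_\mu(\psi,\varphi\circ f^n)$ are continuous on the Banach space $\mathrm{DSH}(\mathbb P^k)$, and their norms tend to infinity. By the Banach–Steinhaus theorem, they are unbounded at some fixed $\psi$. For this $\psi$,
$$\limsup_{n\to\infty}|\operatorname{Cov}_\mu(\psi,\varphi\circ f^n)|^{1/n}\ge1/d.$$
Theorem 1(b) gives the reverse inequality. ∎

## References

[BD] F. Bianchi, T.-C. Dinh, *Every complex Hénon map is exponentially mixing of all orders and satisfies the CLT*, Forum Math. Sigma 12 (2024), e4.

[BKL] O. Butterley, N. Kiamari, C. Liverani, *Locating Ruelle–Pollicott resonances*, arXiv:2012.13145.

[Di] T.-C. Dinh, *Decay of correlations for Hénon maps*, Acta Math. 195 (2005), 253–264.

[DNS] T.-C. Dinh, V.-A. Nguyên, N. Sibony, *Exponential estimates for plurisubharmonic functions and stochastic dynamics*, J. Differential Geom. 84 (2010), 465–488.

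[DS1] T.-C. Dinh, N. Sibony, *Decay of correlations and the central limit theorem for meromorphic maps*, Comm. Pure Appl. Math. 59 (2006), 754–768.

[DS2] T.-C. Dinh, N. Sibony, *Super-potentials of positive closed currents, intersection theory and dynamics*, Acta Math. 203 (2009), 1–82.

[DS3] T.-C. Dinh, N. Sibony, *Rigidity of Julia sets for Hénon type maps*, J. Mod. Dyn. 8 (2014), 499–548.

[DV] H. De Thélin, G. Vigny, *Exponential mixing of all orders and CLT for generic birational maps of $\mathbb P^k$*, arXiv:2402.01178.

[Ga] D. Galli, *A cohomological approach to Ruelle–Pollicott resonances and speed of mixing of Anosov diffeomorphisms*, arXiv:2405.17045.

[Si] N. Sibony, *Dynamique des applications rationnelles de $\mathbb P^k$*, Panor. Synthèses 8 (1999), 97–185.

[Ve] M. Vergamini, *log-Hölder regularity of currents and equidistribution towards Green currents*, arXiv:2510.00789.

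[Vi] G. Vigny, *Exponential decay of correlations for generic regular birational maps of $\mathbb P^k$*, Math. Ann. 362 (2015), 1033–1054.

[VW] M. Vergamini, H. Wu, *Mixing and CLT for Hénon–Sibony maps: plurisubharmonic observables*, arXiv:2407.15418.

[Wu] H. Wu, *Exponential mixing property for Hénon–Sibony maps of $\mathbb C^k$*, arXiv:1910.02437.
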